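# Infinitely many closed geodesics on orbifolds whose cohomology has one generator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guruprasad and Haefliger proved that a compact simply connected Riemannian orbifold has infinitely many closed geodesics if its rational cohomology needs two generators. We obtain the same conclusion when the orbifold cohomology, localized at 2, has a single generator. No assumption is made on the metric or on the isotropy groups. This covers all weighted projective spaces, and shows that every closed 4-manifold with finite fundamental group has infinitely many closed geodesics.

## 1. Summary of the results

Let $Q$ be a compact connected Riemannian orbifold of dimension $n\ge2$, with underlying space $|Q|$ and classifying space $BQ$. We use the terminology of Guruprasad and Haefliger [8]. Closed geodesics have positive length, and they are counted by their images in $|Q|$. A closed geodesic is *reversible* if it coincides with its inverse up to a translation of the parameter. This requires an isotropy group of even order.

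By [8], $Q$ has a closed geodesic if its fundamental group is finite. It has infinitely many if it is simply connected and its rational cohomology is not generated by one element. The second result leaves out the standard non-developable orbifolds, the weighted projective spaces. Lange [11] settled dimension two. For manifolds, a recent preprint of OpenAI [14] treats the standard spheres, and Chen, Deng and Zhang [1] extend it to the standard projective spaces. Both use the symmetric metric to compute the equivariant cohomology of the loop space.

The following theorem is proved in 6.2. Here $\mathbb Z_{(2)}$ is the ring of fractions with odd denominator.

**Theorem.** *Assume that the fundamental group of $Q$ is finite, and let $\tilde Q$ be the universal covering. If the algebra $H^*(B\tilde Q;\mathbb Z_{(2)})$ is generated by one homogeneous element, then $Q$ has infinitely many closed geodesics. If moreover $\tilde Q$ has an isotropy group of even order, infinitely many of them are reversible.*

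The consequences below are derived in 6.3. We write $\mathbb F=\mathbb Z/2$.

**Corollary.** *In dimension at least two, there are infinitely many closed geodesics for every Riemannian metric on:*

1) *a weighted projective space, and more generally the quotient of a closed simply connected $\mathbb F$-homology sphere by an almost free, generically free action of $S^1$ or $SU(2)$;*

2) *a closed simply connected manifold whose $\mathbb F$-cohomology has one generator, for instance an exotic sphere or a manifold homotopy equivalent to a simply connected projective space;*

3) *a compact orbifold of dimension at most four with finite fundamental group and isotropy groups of odd order, in particular a closed 4-manifold with finite fundamental group;*

4) *a closed simply connected manifold whose based loop space has $\mathbb F$-Betti numbers of at most polynomial growth.*

One would like to remove the cohomological hypothesis altogether. We have not achieved this; Remark 6.3.2 describes what remains.

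The proof follows the strategy of [14]. One counts the cohomology classes of a sublevel that do not extend to the whole loop space, bounds their number, and compares each level with its double by Smith theory. A related use of Smith theory appears in [2]. The identity in 3.2 and its transfer by Mayer–Vietoris sequences are adapted from [14] and [1], which build on [4] and [9]. No result of [14] or [1] is assumed.

There are three new points.

- We work with paths joining fixed sets of local involutions, which brings in even isotropy.
- The equivariant classes are constructed without a model metric.
- A vanishing lemma for an Euler class removes the need for index estimates.

Section 2 contains the definitions and the cohomological consequences of the hypothesis. Section 3 studies the length filtration of the based loop space. Section 4 introduces the orbifold of paths on which we do Morse theory, and Section 5 describes its cohomology. The geodesics are found in Section 6. We assume familiarity with [8] and with the classical theory of closed geodesics.

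## 2. The orbifold of involutions

### 2.1 Conventions

Coefficients are in $\mathbb F$ unless indicated, and $H^*(Z)$ means $H^*(BZ)$ for an orbifold $Z$. Our auxiliary orbifolds may be non-effective or infinite dimensional. They are quotients of manifolds by almost free actions of compact Lie groups, and $BZ$ is the Borel construction.

An orbifold is *odd* if all its isotropy groups have odd order. In finite dimension its underlying space is then an $\mathbb F$-homology manifold. If $Z$ is odd outside a closed suborbifold $Z'$, then $H^*(Z,Z')=H^*(|Z|,|Z'|)$.

**2.1.1. Lemma.** *Let $B=B_1\cup B_2$ be an open cover of a connected space whose fundamental group has order at most two. Suppose that multiplication by $\omega\in H^*(B,B_2)$ is a bijection*
$$H^*(B_1)\to H^*(B_1,B_1\cap B_2)=H^*(B,B_2).$$
*Then the same holds after pulling back to the total space of a fibration over $B$.*

*Proof.* Every local system of $\mathbb F$-vector spaces on $B$ is an extension of two trivial ones. Apply the five lemma and compare the Serre spectral sequences. $\square$

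**2.1.2. The two cases.** Until the end of 6.2, $Q$ is simply connected and $H^*(BQ;\mathbb Z_{(2)})$ is generated by a class $x$ of degree $d\ge2$. The top rational cohomology is in degree $n$. Hence $n=hd$, and $x^j$ has infinite order exactly when $j\le h$. Put
$$\rho=n+d-2.$$

*Case I: $Q$ is odd.* Then $H^*(Q)=\mathbb F[x]/(x^{h+1})$. Let $Y$ be the orbifold quotient of $Q\times Q$ by the exchange of the factors.

*Case II: $Q$ is not odd.* Let $Y=Q$.

In both cases $Y=FY/G$, where $FY$ is the manifold of orthonormal frames and $G=O(\dim Y)$. The *orbifold of involutions* is $N=\hat N/G$, where
$$\hat N=\{(f,\sigma)\in FY\times G:\ \sigma\text{ has order two and } f\sigma=f\}.$$
In a chart, $N$ is the disjoint union of the fixed sets of the involutions, divided by the group of the chart. The map $N\to Y$ is a totally geodesic immersion, and $\sigma$ acts by $-1$ on its normal bundle $\nu$. In Case I, $BN\simeq BQ\times B\mathbb Z/2$, so $H^*(N)=\mathbb F[w,x]/(x^{h+1})$ with $\deg w=1$.

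### 2.2 Cohomology of the pair $(Y,N)$

**2.2.1. Lemma.** *In an isotropy group of $Y$, two commuting involutions are equal.*

*Proof.* In Case I the Sylow 2-subgroups have order at most two. In Case II, let $\Gamma$ be a subgroup of an isotropy group. The map $B\Gamma\to BQ\to BO(n)$ comes from a faithful representation, so $H^*(\Gamma)$ is a finite module over $H^*(Q)$ (see [15]). The Betti numbers of $Q$ are bounded, so $\Gamma\ne(\mathbb Z/2)^2$. $\square$

It follows that the involutions of an isotropy group $\Gamma$ are conjugate. The centralizer $C$ of one of them contains a Sylow 2-subgroup, and $C\cap gCg^{-1}$ has odd order for $g\notin C$. The double coset formula gives $H^*(\Gamma)\cong H^*(C)$.

Thus $|N|$ is the set of points of $|Y|$ with even isotropy, and its inverse image in $BY$ has the cohomology of $N$. Let $U\subset BY$ be the inverse image of an open regular neighbourhood of $|N|$, and let $W$ be that of $|Y|\setminus|N|$. Then $BY=U\cup W$ and $H^*(U)=H^*(N)$. The spaces $H^*(W)$ and $H^*(BY,U)$ are finite dimensional and Poincaré dual to each other. Let $A\subset H^*(N)$ be the image of $H^*(Y)$.

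**2.2.2. Proposition.** *There are classes $\alpha\in H^*(BY,U)$, $\beta\in H^*(BY,W)$ and $e\in H^*(N)$ with the following properties.*

a) *The multiplications $\alpha:H^*(W)\to H^*(BY,U)$ and $\beta:H^*(U)\to H^*(BY,W)$ are bijective, and $\deg\alpha+\deg\beta=\rho+2$.*

b) *The restriction of $\beta$ to $N$ is not a zero divisor.*

c) *$H^*(N)=A+eA$. Moreover $\deg e\ge2$ in Case I and $\deg e\ge1$ in Case II.*

*Proof. Case I.* Consider first the double covering. Its underlying space is $X\times X$, where $X=|Q|$; let $\Delta$ be the diagonal. The group $H^*(X\times X,\Delta)$ is the ideal generated by $x_1+x_2$, and has dimension $h(h+1)$.

By duality, $H^*(X\times X,X\times X\setminus\Delta)$ is free over $H^*(X)$ on a class of degree $n$, and injects into $H^*(X\times X)$. So $H^*(X\times X\setminus\Delta)$ is a quotient of $H^*(X\times X)$ of dimension $h(h+1)$. This proves a) on the double covering. The two generators are invariant and of lowest degree, so they descend to classes $\alpha,\beta$. The spectral sequence of the covering then gives a).

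Multiplication by $\beta|_N$ is the composite
$$H^*(U)\cong H^*(BY,W)\to H^*(Y)\to H^*(U),$$
which is injective in high degrees. Its kernel is therefore a finite dimensional ideal of $H^*(N)$, and so is zero.

Finally, $A$ contains $w$ and the restriction $x^2+w^dx$ of Steenrod's external square of $x$. Hence c) holds with $e=x$.

*Case II.* The proof of 2.2.1, applied to $\Gamma=\mathbb Z/2$, shows that $H^*(Q)$ is infinite dimensional. By universal coefficients it has a basis consisting of the $x^j$, $j\ge0$, and one class in each degree $jd-1$, $j>h$. Restriction to $N$ is bijective above degree $n$.

The Euler class of $\nu$ is not a zero divisor, by an argument of Duflot [3]. Namely, $\sigma$ defines a map $B\mathbb Z/2\times BN\to BN$ extending the identity of $BN$, and the Euler class pulls back to a monic polynomial in the generator of $H^1(B\mathbb Z/2)$.

Taking suitable powers on the components of $N$, we get a homogeneous non-zero-divisor whose degree is a large multiple of $d$. It must be a power of $x$. Hence $H^*(N)$ is free over $\mathbb F[x]$, with basis $1$ and a class $e$ of degree $\equiv-1 \pmod d$. This gives c).

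It follows that $H^*(Q)$ injects into $H^*(N)$. The cokernel has a basis $x^ie$, $0\le i<l$, made of the classes $x^ie$ of degree less than $n$. Let $\alpha=\delta e$ be the coboundary of $e$. Then the $x^i\alpha$, $i<l$, form a basis of $H^*(BY,U)$.

By duality $l\ge1$ and $\dim H^*(W)=l$, so $1,\dots,x^{l-1}$ is a basis of $H^*(W)$. Consequently $H^*(BY,W)$ is the kernel of $H^*(Q)\to H^*(W)$, and it restricts bijectively onto $x^lH^*(N)$. Take $\beta=x^l$. The relation between the degrees follows from $\deg(x^{l-1}\alpha)=n$. $\square$

**2.2.3. Lemma.** *Let $q$ be a point of $Q$ with trivial isotropy, and let $Q'=Q\setminus\{q\}$. Multiplication by $x$ maps $H^*(Q')$ bijectively onto $H^*(Q,q)$. As an endomorphism of $H^*(Q')$, it is injective on $H^{n-1}(Q')$, and its image contains all classes of degree $\ge n$.*

*Proof.* In Case I, $H^*(Q')=\mathbb F[x]/(x^h)$. In Case II, take $U$ away from $q$. Removing $q$ deletes just the top class $x^{l-1}\alpha$ from $H^*(BQ,U)$. So $H^*(Q')$ is the free $\mathbb F[x]$-submodule of $H^*(N)$ with basis $1,x^{l-1}e$, of degrees $0,n-1$. On the other hand $H^*(Q)$ has basis $1,x^le$. $\square$

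## 3. The length filtration of the based loop space

Let $\Omega_{y,y'}$ be the Hilbert manifold of $H^1$-paths in $Q$ joining two points of uniformizing charts. It has the weak homotopy type of the loop space of $BQ$ [8, 3.3.5].

In any space of paths, a superscript $a$ denotes the subspace where the length $L$ is less than $a$. By the usual reparametrization argument, this subspace is weakly equivalent to the sublevel $\{\sqrt{2E}<a\}$ of the energy. The *level* $\ell(u)$ of a homology class is the infimum of the $a$ for which $u$ comes from that subspace.

Fix two distinct points $q,q'$ with trivial isotropy, and put $\Omega=\Omega_{q,q}$. We identify the homology of the various $\Omega_{y,y'}$ by attaching fixed paths. This changes levels by a bounded amount.

### 3.1 The homology of $\Omega$

Let $\Pi$ be the contractible space of paths issuing from $q'$, and let $\Pi'=\Pi\setminus\Omega_{q',q}$. For $i>0$ define
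$$\kappa:H_i(\Omega_{q',q'})\to H_i(\Pi')\cong H_{i+1}(\Pi,\Pi')\cong H_{i+1-n}(\Omega_{q',q}).$$
Geometrically, $\kappa$ cuts a generic family of loops at its passages through $q$ and keeps the initial pieces. For $v$ of positive degree we have
$$\kappa(uv)=u\,\kappa(v),\tag{3.1.1}$$
since the cuts made in the first factor give a family that factors through a manifold of too small a dimension.

**3.1.2. Lemma.** *The Poincaré series of $\Omega$ is $(1+t^{d-1})/(1-t^\rho)$. The generators $\xi\in H_{d-1}(\Omega)$ and $\Theta\in H_\rho(\Omega)$ satisfy $\kappa(\Theta)=\xi$.*

*Proof.* By 2.2.3 and 2.1.1, $\tilde H^j(\Omega)\cong H^{j+1-d}(\Pi')$. By the Thom isomorphism, $\tilde H^j(\Pi')\cong H^{j+1-n}(\Omega)$. This gives the series, and also $H^\rho(\Pi')=\mathbb F$.

Consider the spectral sequence of $\Pi'$ over $BQ'$. The terms of total degree $\rho$ and positive base degree lie in rows $0$ and $d-1$. The differential between these rows is multiplication by $x$, so these terms disappear by 2.2.3. Hence $H^\rho(\Pi')$ restricts isomorphically to the fibre. $\square$

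Reversal of loops is an anti-automorphism of $H_*(\Omega)$. It is the identity, since each degree has dimension at most one. So the Pontryagin product is commutative.

### 3.2 Cutting and joining

**3.2.1. Lemma.** *Let $v\in H_i(\Omega^b_{q',q'})$ and $p=i+1-n$. Let $r\ge0$ be such that $\kappa(v)\in H_p(\Omega_{q',q})$ does not come from $\Omega^r_{q',q}$. Let $u\in H_j(\Omega^a_{q,q})$. Assume either that $j>p$, or that $r=0$ and $u$ vanishes in $H_j(\Omega)$.*

*Then there are classes $u'\in H_{j-i}(\Omega_{q,q'}^{a-r})$ and $v'\in H_0(\Omega_{q,q'}^{b-r})$, with $v'$ represented by an odd number of points, such that*
$$uv'=u'v\quad\text{in }H_j(\Omega_{q,q'}^{a+b-r}).$$

*Proof.* Choose $\omega\in H^p(\Omega_{q',q},\Omega^r_{q',q})$ with value $1$ on $\kappa(v)$. By Thom's theorem, $u$ and $v$ are represented by generic smooth families of loops $f$ and $g$, parametrized by closed manifolds $Z$ and $Z'$.

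Let $M$ be the set of coincidences $f(s)=g(t)$, where a coincidence includes the germ of the change of charts identifying the two points. It is a compact manifold of dimension $j+p+1$. It has no corners, because $q\neq q'$.

Let $Z_1\subset Z\times[0,1]$ be the set where $f(s)=q'$, and let $Z_1'\subset Z'\times[0,1]$ be the set where $g(t)=q$. These are closed manifolds, of dimensions $j+1-n$ and $p$.

On $M$ define the paths
$$\varphi=g|_{[0,t]}\cdot f|_{[s,1]},\qquad \psi=f|_{[0,s]}\cdot g|_{[t,1]}.$$
Their lengths have sum less than $a+b$. The class $\varphi^*\omega$ is supported on $\{L(\varphi)\ge r\}$, a compact subset of the open set $\{L(\psi)<a+b-r\}$. Cap it with $[M]$ in this open set, take the boundary, and apply $\psi$. We obtain four classes in $H_j(\Omega^{a+b-r}_{q,q'})$ with sum zero, one for each part of $\partial M$.

- The part $s=1$ is $Z\times Z_1'$, with $\varphi=g|_{[0,t]}$. It contributes $uv'$, where $v'$ is the image of $\varphi^*\omega\cap[Z_1']$ under $g|_{[t,1]}$. The number of points of $v'$ is $\langle\omega,\kappa(v)\rangle=1$ modulo two.
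- The part $t=0$ is $Z_1\times Z'$, with $\varphi=f|_{[s,1]}$. It contributes $u'v$, where $u'$ is the image of $\varphi^*\omega\cap[Z_1]$ under $f|_{[0,s]}$.
- On the part $t=1$, the map $\psi$ factors through $Z_1$. The contribution vanishes since $\dim Z_1<j$.
- On the part $s=0$, the map $\psi$ factors through $Z_1'$. The contribution vanishes if $j>p$. If $r=0$, it is the image of $(\varphi^*\omega/[Z])\cap[Z_1']$ with $\varphi=g|_{[0,t]}\cdot f$. This slant product is zero when $u$ vanishes in $H_j(\Omega)$.

In the first two items the piece tested by $\omega$ has length at least $r$ on the support of $\varphi^*\omega$. This gives the stated levels for $u'$ and $v'$. $\square$

Take $v=\Theta$ and $r=0$. We see that every class of degree $\ge\rho$ is a multiple of $\Theta$. Hence the classes $\Theta^m$ and $\xi\Theta^m$, $m\ge0$, form a basis of $H_*(\Omega)$.

### 3.3 Tame filtrations

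A filtered space $Z=\bigcup_{a>0} Z^a$ is *tame of slope $\lambda>0$* if there is a constant $C$ such that

(i) $H_j(Z^a)\to H_j(Z^{a+C})$ is zero for $j>\lambda a+C$;

(ii) $H_j(Z,Z^a)\to H_j(Z,Z^{a+C})$ is zero for $j<\lambda a-C$.

The same definition applies relative to a subspace contained in every $Z^a$. Tameness is unaffected by equivalences that shift the filtration by a bounded amount. If two open subsets and their intersection are tame of slope $\lambda$, the Mayer–Vietoris sequences show that their union is too.

**3.3.1. Lemma.** *Tameness is equivalent to the existence of a constant $C'$ such that*

a) *a class of $H_*(Z^a)$ that vanishes in $Z$ vanishes in $Z^{a+C'}$;*

b) *$|\ell(u)-j/\lambda|\le C'$ for every non-zero $u\in H_j(Z)$.*

*Proof.* Properties a) and b) give (i) at once, and they give (ii) by the exact sequence of $(Z,Z^a)$. Conversely, (i) and (ii) give the two inequalities in b). To prove a), use (i) if $j>\lambda a+C$. Otherwise pass to the level $a+(2C+2)/\lambda$ and use (ii) in degree $j+1$. $\square$

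**3.3.2. Proposition.** *The spaces $\Omega_{y,y'}$ are tame, with a common slope.*

*Proof.* It suffices to treat $\Omega$. Put $\ell_m=\ell(\Theta^m)$. Below, $C$ denotes various constants independent of $m$, $j$ and $a$.

The generator of $H^{d-1}(\Omega)$ is primitive. Its cap product is therefore a derivation of $H_*(\Omega)$, and it does not raise levels. For $m$ odd, it maps $\kappa(\Theta^m)=\Theta^{m-1}\xi$ to $\Theta^{m-1}$. Since $\ell_m\le\ell_{m-1}+\ell_1$, we get
$$\ell(\kappa(\Theta^m))\ge\ell_m-C.$$

We can thus apply 3.2.1 to a representative $v$ of $\Theta^m$, with $b=\ell_m+1$ and with $b-r$ bounded. Paths of bounded length are all homotopic to a fixed path through paths of bounded length, so $v'$ can be absorbed in the constants. The result is:

(∗) *For $m$ odd, $j\ge m\rho$ and $u\in H_j(\Omega^a)$, there is $u'\in H_{j-m\rho}(\Omega^{a-\ell_m+C})$ with $u=u'v$ at a level $a+O(1)$.*

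Multiplication by $\Theta$ is injective. So (∗) gives
$$|\ell(u\Theta^m)-\ell(u)-\ell_m|\le C$$
for every non-zero homogeneous $u\in H_*(\Omega)$ and every odd $m$. Writing an even $m$ as $(m-1)+1$ extends this to all $m$.

The sequence $\ell_m$ is then additive up to a bounded error, so $\ell_m=\mu m+O(1)$. Here $\mu>0$, because each sublevel has a finite dimensional model. This proves b) with $\lambda=\rho/\mu$.

In degrees $j<2\rho$, property a) follows from the second alternative of 3.2.1 with $v=\Theta^3$, since $u'$ then has negative degree.

For larger $j$, choose $m$ odd with $0\le j-m\rho<2\rho$ and apply (∗). If $u$ vanishes in $\Omega$, so does $u'$. By the low degree case, $u'$ vanishes at a level $a-\ell_m+C$. Hence $u$ vanishes at a level $a+C$. $\square$

## 4. The orbifold of paths with ends on $N$

### 4.1 Definition

Let $\hat P$ be the Hilbert manifold of triples $(\sigma,c,\sigma')$, where $c:[0,1]\to FY$ is a horizontal $H^1$-path and $(c(0),\sigma)$, $(c(1),\sigma')$ lie in $\hat N$. Put $P=\hat P/G$, filtered by length. Reversal of triples is an involution $\tau$ commuting with $G$.

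The critical points of positive energy are the geodesics orthogonal to $N$ at both ends.

In Case I, a path in $Q\times Q$ with ends on the diagonal is a free loop of $Q$. So $P$ is the quotient of the free loop orbifold $\Lambda Q$ of [8] by the reflection $t\mapsto-t$. The energies are proportional, and $\tau$ is induced by the half-turn of the circle.

In Case II, a critical point extends by reflection at its ends to a reversible closed geodesic of $Q$.

Regular and critical values always refer to $\sqrt{2E}$. There are no small positive critical values [8, 2.4.6].

Let $P_N\subset P$ consist of the triples with $\sigma=\sigma'$ and $c\sigma=c$. Shrinking paths to their midpoints retracts each $P_N^a$ onto $N$, equivariantly for $\tau$.

An involution of $G$ fixing a triple commutes with $\sigma$ and $\sigma'$, so it equals both by 2.2.1. Therefore $P$ is odd outside $P_N$. For $0<a\le\infty$ put
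$$R_a=H^*(P^a,N)=H^*(|P^a|,|P_N^a|),$$
$$\mathcal E_a=H_\tau^*(P^a,N)=H^*_\tau(|P^a|,|P_N^a|),$$
where $H_\tau^*$ is Borel cohomology. Then $\mathcal E_a$ is a module over $H^*(B\mathbb Z/2)=\mathbb F[z]$, and there is an exact sequence
$$\cdots\to\mathcal E_a\xrightarrow{\ z\ }\mathcal E_a\to R_a\to\mathcal E_a\xrightarrow{\ z\ }\cdots\tag{4.1.1}$$
For a finite regular value $a$, approximation by broken geodesics shows that $R_a$ is finite dimensional. Hence $\mathcal E_a$ is finitely generated.

### 4.2 Doubling

Define
$$D(\sigma,c,\sigma')=(\sigma,\ c\cdot\overline{c\sigma'},\ \sigma'\sigma\sigma'),$$
where the bar denotes the reversed path. The map $D$ doubles lengths and sends critical points to critical points.

It intertwines $\tau$ on the target with the involution of the source that moves each triple by its own $\sigma'\in G$. The latter involution is trivial on $|P|$. We thus obtain homomorphisms
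$$D^*:\mathcal E_{2a}\to R_a[z],\qquad 0<a\le\infty,$$
compatible with restrictions.

**4.2.1. Lemma.** *If $2a$ is a finite regular value, $D^*$ becomes bijective when $z$ is inverted.*

*Proof.* Use energy sublevels and broken geodesics with an even number of equal time intervals. The localization theorem [15] then reduces the question to the fixed set of $\tau$ in $|P^{2a}|$, relative to its intersection with $|P_N|$.

Consider a triple representing a fixed point outside $|P_N|$. Its stabilizer in $G\times\langle\tau\rangle$ has order twice an odd number. So it contains an involution $(\sigma'',\tau)$, unique up to conjugation. Here $\sigma''$ is an involution or the identity, and $c(1-t)=c(t)\sigma''$.

Let $P_1$ be the orbifold of triples $(\sigma,c,1)$ with free end point, and define $D$ on $P_1$ by the same formula. We have shown that $D$ identifies the fixed set outside $|P_N|$ with
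$$(|P^a|\setminus|P_N^a|)\ \sqcup\ (|P_1^a|\setminus|P_N^a|).$$
On the compact broken geodesic models this is a relative homeomorphism. The second piece contributes nothing, since both $P_1^a$ and $P_N^a$ retract onto $N$. $\square$

### 4.3 Tameness of $P$

Let $\varepsilon\in H^*(P)$ be the Euler class of $\nu$, pulled back by the initial point. The next argument is an orbifold version of moving the cutting time in a loop coproduct (compare [16]).

**4.3.1. Lemma.** *There is an integer $M$ such that the cap product with $\varepsilon^M$ vanishes on $H_*(P^a,N)$ and on $H_*(P,P^a)$, for all $a$.*

*Proof.* The constant paths form a non-degenerate critical suborbifold $N\sqcup N'$, where $N'$ is defined by $\sigma\ne\sigma'$. For small $\delta$, the sublevel $P^\delta$ is the disjoint union of two neighbourhoods retracting onto $N$ and $N'$.

Since $N'$ is odd and compact, some power $\varepsilon^{M'}$ vanishes on it. By the exact sequences of triples, it is enough to prove that $\varepsilon^{M'+1}$ annihilates $H_*(P^a,P^\delta)$ for $\delta<a\le\infty$.

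Represent a class $\zeta$ by a compact manifold $(Z,\partial Z)\to(BP^a,BP^\delta)$. This is a family of triples $(\sigma_y,c_y,\sigma'_y)$, $y\in Z$. Let $Z'$ be the space of triples $(y,s,v)$, where $v\in\nu$ has length less than $\eta$ and is given with an identification of $\exp v$ with $c_y(s)$.

For small $\eta$, the projection $Z'\to Z\times[0,1]$ is a local homeomorphism. On $Z'$, the vector $v$ is a section of $\nu$ with compact zero set. Its Euler class therefore has compact support, and is dual to a class in $H_*(Z',\partial Z')$.

Map $Z'$ to $BP$ by following first $t\mapsto\exp tv$ and then $c_y|_{[s,1]}$. If $\eta$ is small enough, the image lies in $BP^a$, and the parts of $\partial Z'$ over $\partial Z$ and over $s=1$ go into $BP^\delta$. So the part over $s=0$ contributes zero to $H_*(P^a,P^\delta)$.

Over $s=0$, the geodesic $\exp tv$ with the involutions at its two ends is itself a point of $P^\delta$. Where this point is near $N$, the geodesic is short, is normal to a totally geodesic fixed set, and has both ends on it. So $v=0$, and this portion is a copy of $Z$ contributing $\varepsilon\cap\zeta$.

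On the remaining portion, $\varepsilon$ is pulled back from the neighbourhood of $N'$. Its contribution is thus annihilated by $\varepsilon^{M'}$. Hence $\varepsilon^{M'+1}\cap\zeta=0$. $\square$

**4.3.2. Proposition.** *$P$ is tame relative to $N$.*

*Proof.* Let $S_M\to N$ be the sphere bundle of $\nu^{\oplus M}$. It is an odd orbifold, since the only involution in an isotropy group of $N$ acts by $-1$ on $\nu$.

Pull $S_M$ back to $P$ by the initial point. In Case II, pull back $S_{2M}$ by the end point as well. Call the resulting filtered orbifold $P'$.

By 4.3.1 and the Gysin sequences, the homology groups of $P'$ map onto the corresponding groups $H_*(P^a,N)$ and $H_*(P,P^a)$. For the second bundle one uses 4.3.1 at the end point. The $M$-th power of that Euler class annihilates these groups of $P$, so its $2M$-th power annihilates the groups of the first bundle.

The part of $P'$ over $N$ has finite dimensional homology. It therefore suffices to show that $P'$ is tame.

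Now $P'$ projects to a compact odd orbifold $B$, namely $S_M$ in Case I and $S_M\times S_{2M}$ in Case II. In Case II, the fibre over a point of a chart is a space $\Omega_{y,y'}$. In Case I it is a space $\Omega_{y,y}$, with its energy multiplied by a fixed constant. By 3.3.2 the fibres are tame with a common slope.

The part over a small convex subset of a chart is equivalent to a fibre, with a bounded shift of lengths, as one sees by attaching short paths. By Mayer–Vietoris, the part over a finite union of convex sets is tame.

Cover $|B|$ by finitely many small balls. Each intersection of these balls is the quotient of such a union by a group of odd order. Homology over the quotient is a natural direct summand of homology over the union, so tameness passes to the quotient. Applying Mayer–Vietoris to this cover finishes the proof. $\square$

## 5. The cohomology of $P$

### 5.1 Generators

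Let $\mathcal P$ be the space of continuous paths in $BY$ with both ends in $U$, and let $\mathcal P_0\cong U$ be the subspace of constant paths. Evaluation gives a $\tau$-equivariant map $(BP,BN)\to(\mathcal P,\mathcal P_0)$.

It covers the cohomology isomorphism $BN\times BN\to U\times U$, and it is a weak equivalence on the fibres [8, 3.2.2 and 3.3.5]. As in 2.1.1, it is an isomorphism in cohomology. So we may compute $R=R_\infty$ and $\mathcal E_\infty$ on $(\mathcal P,\mathcal P_0)$.

Write $c_{st}$ for the reparametrized restriction of $c$ to $[s,t]$. For $f\in H^*(N)=H^*(U)$, let $f_0,f_1\in H^*(\mathcal P)$ be its pullbacks by the two ends. The symbol $\int$ denotes the suspension isomorphism for a parameter interval or simplex, relative to its boundary.

Define a class $b_1\in R$ and a product on $R$ by
$$b_1=\int_t\alpha(c(t)),\qquad u*v=\int_s u(c_{0s})\,\beta(c(s))\,v(c_{s1}).$$
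The last integrand is defined where $c(s)\in U$. It extends by excision, because $\beta$ is relative to $W$. It is relative to $s=0,1$ because $u$ and $v$ are relative to $\mathcal P_0$.

This is a form of the Goresky–Hingston product [4]. It is associative, it is reversed by $\tau$, and
$$f_0(u*v)=(f_0u)*v,\qquad (f_1u)*v=u*(f_0v).\tag{5.1.1}$$
Let $b_m$ be the $m$-th $*$-power of $b_1$. It is $\tau$-invariant and has degree $\deg\alpha-1+(m-1)\rho$.

**5.1.2. Lemma.** *The $b_m$ are non-zero, and the classes $f_0b_m$, for $f\in H^*(N)$ and $m\ge1$, span $R$.*

*Proof.* Let $\mathcal X$ be the space of paths in $BY$ starting in $U$, fibred over $BY$ by the end point. It retracts onto $\mathcal P_0$. Its part over $U$ is $\mathcal P$; let $\mathcal X_W$ be its part over $W$. Define $I_\alpha:H^*(\mathcal X_W)\to R$ and $I_\beta:R\to H^*(\mathcal X_W)$ by
$$I_\alpha(v)=\int_t v(c_{0t})\,\alpha(c(t)),\qquad I_\beta(u)=\int_s u(c_{0s})\,\beta(c(s)).$$

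The coboundary $R\to H^*(\mathcal X,\mathcal P)$ is bijective and sends $I_\alpha(v)$ to $\alpha v$. By 2.2.2 a) and 2.1.1, $I_\alpha$ is bijective.

For the same reason, multiplication by $\beta$ identifies $H^*(\mathcal P)=H^*(U)\oplus R$ with $H^*(\mathcal X,\mathcal X_W)$. The map from this group to $H^*(\mathcal X)=H^*(U)$ is zero on $R$. It is injective on the other summand by 2.2.2 b).

The coboundary of $I_\beta(u)$ is $\beta u$. Hence $I_\beta$ is injective, and $H^*(\mathcal X_W)$ is spanned by its image together with the classes $f_0$.

Finally, $I_\alpha(f_0)=f_0b_1$ and $I_\alpha I_\beta(u)=u*b_1$. Both assertions follow by induction. $\square$

**5.1.3. Lemma.** *The classes $f_0b_1$ and the classes $f_1b_1$, for $f\in H^*(N)$, form the same subspace of $R$.*

*Proof.* By 2.2.2 a) and b), $H^*(BY,W)$ injects into $H^*(Y)$. So $H^*(Y)$ maps onto $H^*(W)$, and $H^*(BY,U)=H^*(Y)\alpha$. Therefore $\int_t\alpha'(c(t))\in Ab_1$ for every $\alpha'\in H^*(BY,U)$. The notation is unambiguous because $f_0=f_1$ for $f\in A$.

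Taking $\alpha'=Sq^{\deg\alpha-1}\alpha$ shows that the cup square $b_1^2$ lies in $Ab_1$. The image of $\int_t(\delta e)(c(t))$ in $H^*(\mathcal P)$ is $e_0+e_1$. Hence
$$(e_0+e_1)b_1\in Ab_1^2\subset Ab_1.$$
The lemma now follows from 2.2.2 c). $\square$

### 5.2 Equivariant lifts

Let $\mathcal L\subset R$ be the image of $\mathcal E_\infty$. Let $\mathcal L_0\subset\mathcal L$ be the image of the kernel of $D^*:\mathcal E_\infty\to R[z]$. Both are $A$-modules, because evaluation at the midpoint is $\tau$-invariant.

**5.2.1. Proposition.** *The class $b_m$ lies in $\mathcal L_0$ for $m$ odd, and $R=\mathcal L+e_0\mathcal L_0$.*

*Proof.* Let $m=2k$. By 5.1.3 and (5.1.1), each class $f_0b_m$ can be written as
$$\int_s b_k(c_{0s})\,(g\beta)(c(s))\,b_k(\overline{c_{s1}})\qquad\text{with } g\in H^*(N).$$
Let $\tau$ act on the parameter by $s\mapsto1-s$. It preserves the point $c(s)$ and exchanges the paths $c_{0s}$ and $\overline{c_{s1}}$. Replacing the two outer factors by Steenrod's external square of $b_k$ gives an equivariant lift of the integrand. Equivariant integration over the interval shows that $f_0b_m\in\mathcal L$.

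Let $m=2k+1$. Then
$$b_m=\int_{s\le t\le s'}(\beta b_k)(c_{0s})\ \alpha(c(t))\ (\beta b_k)(\overline{c_{s'1}}),$$
where $\beta b_k\in H^*(\mathcal X,\mathcal X_W\cup\mathcal P_0)$. For $k=0$, only the parameter $t$ and the middle factor are present. The integrand is relative to the faces $s=t$ and $t=s'$ because $BY=U\cup W$.

Let $\tau$ act on the parameters by $(s,t,s')\mapsto(1-s',1-t,1-s)$. It preserves $c(t)$ and exchanges the two outer paths. The external square of $\beta b_k$ therefore gives a lift $\tilde b_m\in\mathcal E_\infty$.

A doubled path has its midpoint in $U$. After pulling back by $D$, the equivariant class $\alpha(c(t))$ is thus relative to $\{t=1/2\}$. The two sides of this set are exchanged by $\tau$, so the class is annihilated by $z$. Hence $zD^*\tilde b_m=0$ in $R[z]$, and $D^*\tilde b_m=0$.

For $m$ odd, 2.2.2 c) now gives $f_0b_m\in\mathcal L_0+e_0\mathcal L_0$. We conclude by 5.1.2. $\square$

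## 6. Existence of infinitely many geodesics

### 6.1 Local homological invariants

**6.1.1. Lemma.** *Assume that $Q$ has finitely many closed geodesics (Case I), or finitely many reversible ones (Case II). Then the critical values on $P$ form a closed discrete set, and there is a constant $C$ such that*
$$\dim H^*(P^b,P^a)\le C(b-a+1)$$
*for all regular values $0<a<b$. If $[a,b]$ contains at most one critical value, then $e_0$ annihilates $H^*(P^b,P^a)$.*

*Proof.* The bound is an adaptation of the arguments of Gromoll–Meyer [6] and Grove–Tanaka [7].

The closed geodesics with a given image run along one full unit speed geodesic $\gamma$. As in [8, 4.1], let $H$ be the group of automorphisms of $\gamma$, now including those that reverse the parameter. It acts properly and cocompactly on $\mathbb R$, and it acts on the vector fields along $\gamma$.

In Case I, a critical component belonging to $\gamma$ is a circle, given by an element of $H$ acting as a non-trivial translation. The reflection $t\mapsto -t$ permutes the critical circles of $\Lambda Q$ freely, since $Q$ is odd. In Case II, a critical component is a point, given by two involutions of $H$ acting as distinct reflections.

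In either case the lengths lie in an arithmetic progression. Conjugate data give the same component, so each length occurs for a bounded number of components.

Fix a component, and let $K\subset H$ be the infinite subgroup generated by its defining element or elements. A transversal to the component is uniformized by the small $K$-invariant vector fields along $\gamma$ whose tangential part has mean zero. The kernel of the Hessian there is the space $J^K$ of $K$-invariant normal Jacobi fields.

For small $v\in J^K$, there is a unique small field $\eta(v)$ in the transversal, orthogonal in the mean to $J^K$, such that the Euler–Lagrange expression of $v+\eta(v)$ lies in $J^K+\mathbb R\dot\gamma$. Let $E_K(v)$ be the mean energy density of $v+\eta(v)$. By the splitting lemma [5], the local homology of the energy on the transversal is, up to a shift of degrees, that of the isolated critical point $0$ of $E_K$. It is finite dimensional.

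The Jacobi fields with finite $H$-orbit form a finite dimensional space. So some normal subgroup $H_0$ of finite index fixes them all, and $J^K=J^{KH_0}$.

The conditions defining $\eta(v)$ involve only an $H$-invariant differential operator and mean values over $\mathbb R$. Hence the solution for $KH_0$ is also the solution for $K$, and the germs of $E_K$ and $E_{KH_0}$ agree. Only finitely many subgroups contain $H_0$, so the dimensions of the local homologies are uniformly bounded.

Dividing by the odd isotropy group does not increase the dimension. Including the circle direction at most doubles it (see the tubes of [8, 4.1.5]). This proves the bound.

Finally, each critical component has a neighbourhood with the cohomology of a circle (Case I) or of a point (Case II). By 2.2.2 c), $e_0$ vanishes on that neighbourhood for degree reasons. The last assertion follows by excision. $\square$

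### 6.2 Proof of the theorem

For a regular value $a$, let $V_a$ be the image of $R$ in $R_a$. Following [14], put
$$T(a)=\dim R_a-\dim V_a.$$

**6.2.1. Lemma.** *If $2a$ is regular, then $T(2a)\ge T(a)$. The inequality is strict if some element of $\mathcal L_0$ has a non-zero restriction to $R_{2a}$ that is annihilated by $e_0$.*

*Proof.* Write $\mathcal E_{2a}$ as the sum of a free module and $t$ non-zero cyclic torsion modules. Its rank is $\dim R_a$ by 4.2.1. So (4.1.1) gives
$$\dim R_{2a}=\dim R_a+2t.$$

Let $\mathcal L'$ and $\mathcal L_0'$ be the images of $\mathcal L$ and $\mathcal L_0$ in $R_{2a}$. By 4.2.1, the elements of $\mathcal L_0'$ lift to torsion elements of $\mathcal E_{2a}$. Hence $\dim\mathcal L_0'\le t$.

The image of $\mathcal E_\infty$ in $\mathcal E_{2a}$ is sent by $D^*$ into $V_a[z]$. Modulo torsion it is therefore free of rank at most $\dim V_a$. Reducing modulo $z$ gives $\dim\mathcal L'\le t+\dim V_a$.

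By 5.2.1, $V_{2a}=\mathcal L'+e_0\mathcal L_0'$. Combining these facts,
$$T(2a)-T(a)\ \ge\ t-\dim e_0\mathcal L_0'\ \ge\ \dim\mathcal L_0'-\dim e_0\mathcal L_0'.\qquad\square$$

**6.2.2. End of the proof.** Projection from a finite covering is finite-to-one on the images of closed geodesics, and it preserves reversibility. So we may assume that $Q$ is as in 2.1.2. Suppose that the finiteness hypothesis of 6.1.1 holds.

The number $T(a)$ is the dimension of the kernel of $H_*(P^a,N)\to H_*(P,N)$. By 4.3.2 and 3.3.1, this kernel vanishes at a regular level $a'\le a+C$, with $C$ independent of $a$. It is then a quotient of $H_*(P^{a'},P^a)$. By 6.1.1, $T$ is bounded.

The function $T$ is locally constant on the set of regular values. Let $I$ be an open interval of regular values on which it takes its maximum.

Let $\theta_m$ be the infimum of the $a$ for which $b_m$ is non-zero in $R_a$. By 4.3.2 and 3.3.1, $\theta_m=\mu m+O(1)$ for some $\mu>0$. The length of $2^kI$ tends to infinity with $k$. So for some $k\ge1$ this interval contains a number $\theta_m$ with $m$ odd.

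Choose $\eta>0$ such that $[\theta_m-\eta,\theta_m+\eta]$ contains no critical value other than $\theta_m$. Choose $a\in I$ such that all the numbers $2^ia$ are regular and
$$\theta_m<2^ka<\theta_m+\eta.$$
The restriction of $b_m$ to $R_{2^ka}$ is non-zero. It comes from $H^*(P^{2^ka},P^{\theta_m-\eta})$, so it is annihilated by $e_0$, by 6.1.1. Since $b_m\in\mathcal L_0$, Lemma 6.2.1 gives
$$T(2^ka)>T(2^{k-1}a)\ge\dots\ge T(a).$$
This contradicts the maximality of $T(a)$. $\square$

### 6.3 Consequences

**6.3.1. Proof of the corollary.**

1) The quotient is simply connected. Its classifying space fibres over $BS^1$ or $BSU(2)$, with the homology sphere as fibre. The Euler class is non-zero, because the rational cohomology of the quotient is finite dimensional. By the Gysin sequence, $H^*(BQ;\mathbb Z_{(2)})$ is a quotient of $\mathbb Z_{(2)}[x]$. For the weighted projective space with weights $a_0,\dots,a_h$ without common factor, it is $\mathbb Z_{(2)}[x]/(a_0\cdots a_h\,x^{h+1})$.

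2) The $\mathbb F$-cohomology is never non-zero in two consecutive degrees, so there is no 2-torsion. A lift of the generator then generates the cohomology over $\mathbb Z_{(2)}$.

3) The space $|\tilde Q|$ is a simply connected $\mathbb F$-homology manifold. By duality, its $\mathbb F$-cohomology has one generator unless $n=4$ and $\dim H^2\ge2$. If it has one generator, we argue as in 2). In the remaining case the cohomology lies in even degrees, so the second rational Betti number is also at least two, and [8, 5.2.3] applies.

4) Jones and McCleary [10] prove that such a manifold has infinitely many closed geodesics if its $\mathbb F$-cohomology is not generated by one element. The other case is 2). $\square$

**6.3.2. Remark.** For finite fundamental groups, one case is covered neither by the theorem nor by [8]. It is the case where the cohomology of $B\tilde Q$ has one generator over $\mathbb Q$ but needs several over $\mathbb Z_{(2)}$.

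For manifolds, what remains is purely topological. By 2) and the Gromoll–Meyer theorem, it would suffice to know that the free loop space of a closed simply connected manifold has unbounded $\mathbb F$-Betti numbers whenever its $\mathbb F$-cohomology needs two generators. A proof of this old conjecture is announced in [13]. We have not verified it and do not use it. If it is correct, our theorem completes the proof that every closed manifold of dimension at least two with finite fundamental group has infinitely many closed geodesics.

Our method does not bear on the question of [8, 5.1.2], whether there is even one closed geodesic when the fundamental group is an infinite torsion group. For that question see [12].
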